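\documentclass[11pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\ep}{\epsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{propA}[thmA]{Proposition}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{prob*}{Problem}
\newtheorem{dfn}[thm]{Definition}

\title{Creating negative curvature by branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension at least four, we construct closed negatively curved Riemannian manifolds that cover a locally symmetric manifold of higher rank, branched over a smooth totally geodesic submanifold. The base is the product of an arithmetic hyperbolic manifold with a circle, and the covers are necessarily irregular.
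\end{abstract}

\maketitle

\section{Introduction}

Few constructions of closed negatively curved manifolds are available in high dimensions. Besides the locally symmetric spaces of rank one, there are the branched examples of Mostow-Siu \cite{MS}, Gromov-Thurston \cite{GT}, Deraux \cite{Der} and Stover-Toledo \cite{ST}, the exotic smoothings of Farrell-Jones \cite{FJ}, and the Riemannian hyperbolizations of Ontaneda \cite{Ont}. All of them are assembled from rank one locally symmetric pieces of the same dimension, and the difficulty is to keep the negative curvature that the pieces already have. Gromov \cite[Section 4.4]{Gro} proposed to create negative curvature instead: start from a nonpositively curved manifold with flats, and branch over a codimension 2 locus that cuts all of them. We consider the following class of covers.

\begin{defi*}[Geodesic Branched Cover]
A {\em geodesic branched cover} of a closed Riemannian manifold $V$ is a finite branched cover $M\to V$ whose branch set is a closed embedded totally geodesic submanifold of codimension 2. It is {\em fully ramified} if every point above the branch set has local degree at least $2$. It is {\em simple} if above each point of the branch set there is exactly one point of local degree $2$ and all the others have local degree $1$.
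\end{defi*}

If $V$ is nonpositively curved, then the singular metric induced on $M$ is locally ${\rm CAT}(0)$, see \cite{Gro,CD}. When $V$ is $3$-dimensional, Thurston's hyperbolization theorem turns this into a rich source of negatively curved manifolds. In higher dimensions there are two obstacles. First, branching creates new flats while it destroys the old ones. Bestvina showed that this happens for the covers of the $5$-torus that Gromov had suggested, see \cite{Bra}. Second, the singular metric may not be smoothable. Stadler \cite{Sta} proved that covers of the square of a surface branched over the diagonal have no Riemannian metric of nonpositive curvature. For other products of hyperbolic manifolds, the work of Fornari-Schroeder \cite{FS} and Cho-Lafont-Miller-Minemyer \cite{CLMM} concerns nonpositive and almost nonpositive curvature. This leaves the following Riemannian form of Gromov's proposal.

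\begin{prob*}
In high dimensions, can a geodesic branched cover of a nonpositively curved locally symmetric manifold of higher rank carry a Riemannian metric of negative sectional curvature?
\end{prob*}

We know of no earlier example in any dimension at least five. We show that the answer is yes in all dimensions.

\begin{corA}
\label{cor:main}
For every $d\ge4$ there is a closed Riemannian $d$-manifold of negative sectional curvature which is a geodesic branched cover of a locally symmetric manifold of rank two.
\end{corA}

Our base manifolds are modeled on $\mb{H}^n\times\mb{R}$. We make no claim about tori or about irreducible spaces of higher rank. To state the precise result, recall that an arithmetic hyperbolic manifold is {\em of simplest type} if it is defined by a quadratic form. Closed ones exist in every dimension. They contain infinitely many closed immersed totally geodesic hypersurfaces, and this is the only property that we use.

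\begin{thmA}
\label{thm:main}
Let $Y_0$ be a closed arithmetic hyperbolic manifold of simplest type and of dimension $n\ge3$. There are a finite cover $Y\to Y_0$ and a simple geodesic branched cover $M\to Y\times\mb{S}^1$ such that $M$ admits a Riemannian metric with negative curvature operator.
\end{thmA}

A negative definite curvature operator forces negative sectional curvature, so Corollary \ref{cor:main} follows. The construction produces manifolds that are not locally symmetric.

\begin{thmA}
\label{thm:new}
Let $Y$ be as in Theorem \ref{thm:main}. Among the geodesic branched covers of $Y\times\mb{S}^1$ with negative curvature operator, there are infinitely many homotopy types that contain no locally symmetric manifold.
\end{thmA}

Our manifolds are encoded by {\em patterns}. A pattern is a graph $\Theta$ whose vertices are labeled by separating totally geodesic hypersurfaces of $Y$. The manifold $M(\Theta)$ consists of one copy of $Y\times e$ for each edge $e$, and at a vertex these copies are cross-glued along the two sides of the label. Roughly, $\Theta$ is {\em enclosing} if, for every $y\in Y$, each long path in $M(\Theta)$ lying above $y$ has an unbranched stretch whose labels trap $y$ in a bounded polytope (see Definition \ref{dfn:enclosing}). Theorems \ref{thm:main} and \ref{thm:new} come from the following criterion.

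\begin{thmA}
\label{thm:criterion}
Let $Y$ be a closed hyperbolic manifold of dimension $n\ge3$ and let $\Theta$ be an enclosing pattern over $Y$. Then $M(\Theta)$ admits a Riemannian metric with negative curvature operator.
\end{thmA}

\subsection*{Regular covers}
The covers used by Gromov and Thurston are cyclic. In our setting regular covers, which are always fully ramified, cannot work. The reason is of the same kind as in Bestvina's argument.

\begin{propA}
\label{pro:regular}
Let $Y$ be a closed hyperbolic manifold of dimension $n\ge3$. The fundamental group of every fully ramified geodesic branched cover of $Y\times\mb{S}^1$ contains $\mb{Z}^2$.
\end{propA}

The new flats are made of strips joining two components of the branch set. We avoid them by letting different sheets branch over different hypersurfaces, chosen at random.

\subsection*{Overview and outline}
Section \ref{sec:patterns} introduces patterns and contains the proof of Proposition \ref{pro:regular}.

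In Section \ref{sec:first order} we reduce Theorem \ref{thm:criterion} to a linear problem: find an infinitesimal deformation of the singular metric that makes all flat planes negatively curved and is convex along the singular locus. First variations of curvature on products are classical in the study of positive curvature, see \cite{BDS}. The final step is a smoothing of cone singularities as in \cite{GT}, except that here the singular locus need not stay totally geodesic.

In Section \ref{sec:dual} we solve the linear problem by duality, in the spirit of Sullivan \cite{Sul}. If there is no solution, then there is a measure on the flat planes that no deformation can move. We show that this measure cannot cross the labels, that it vanishes along enclosing stretches, and that it spreads along arbitrarily long paths. These three facts are incompatible.

In Section \ref{sec:existence} we construct enclosing patterns, using the equidistribution of totally geodesic hypersurfaces and the Lov\'asz Local Lemma. Section \ref{sec:proofs} completes the proofs of Theorems \ref{thm:main} and \ref{thm:new}.

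\section{Patterns and branched covers}
\label{sec:patterns}

In Sections \ref{sec:patterns}, \ref{sec:first order} and \ref{sec:dual}, $(Y,g_Y)$ is a closed connected hyperbolic manifold of dimension $n\ge3$.

\begin{dfn}[Wall]
A {\em wall} is a non-empty closed embedded totally geodesic hypersurface $F\subset Y$, possibly disconnected, together with a decomposition $Y=F^+\cup F^-$ into compact codimension 0 submanifolds with $F^+\cap F^-=\partial F^\pm=F$. We call $F^\pm$ the {\em sides} of $F$.
\end{dfn}

If $r$ is the signed distance from $F$, then $g_Y=dr^2+\cosh^2(r)g_F$ on a collar of $F$.

\begin{dfn}[Pattern]
A {\em pattern} over $Y$ is a finite connected metric graph $\Theta$, without loops or multiple edges, with the following data at each vertex $v$.
\begin{itemize}
\item A wall $F_v$, the {\em label} of $v$.
\item A numbering $e_1,\dots,e_{2k}$ of the edges at $v$ by $\mb{Z}/2k\mb{Z}$, where $k=k_v\ge2$.
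\end{itemize}
We say that $e_i$ and $e_{i+1}$ are {\em paired over} $y\in Y$ if either $i$ is odd and $y\in F_v^+$, or $i$ is even and $y\in F_v^-$. The space $M(\Theta)$ is obtained from the disjoint union of the products $Y\times e$ by identifying $(y,v)\in Y\times e_i$ with $(y,v)\in Y\times e_{i+1}$ whenever $e_i$ and $e_{i+1}$ are paired over $y$.
\end{dfn}

\subsection{Geometry}
\label{sec:geometry}
Write $M=M(\Theta)$. At a vertex $v$ all the $2k$ products are glued along a copy $\Sigma_v$ of $F_v$. Set $\Sigma=\bigcup_v\Sigma_v$ and $M^\circ=M-\Sigma$. The product metrics combine to a smooth metric
\[
g_0=g_Y+dt^2
\]
on $M^\circ$. The unit {\em vertical} field $\partial_t$ is defined up to sign, and vectors orthogonal to it are {\em horizontal}.

Near $\Sigma_v$, the $2k$ half-planes with coordinates $(r,t)$, where $t\ge0$ is the distance from $v$ along an edge, glue to a flat cone of angle $2\pi k$. Let $\Omega$ be a small neighborhood of its tip. Then a neighborhood of $\Sigma_v$ is $\Omega\times F$, with $F=F_v$, and
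\begin{equation}
\label{eq:g0}
g_0=g_k+\cosh^2(r)g_F,\qquad g_k=k^{-2}ds^2+s^2d\vartheta^2 .
\end{equation}
Here $\vartheta\in\mb{R}/2\pi\mb{Z}$, and $s$ is $k$ times the distance from the tip. We use $(s,\vartheta)$ as polar coordinates, which makes $M$ a closed smooth $(n+1)$-manifold. The function $r$ is locally affine on the punctured cone. The {\em $i$-th leg} is the ray $r=0$ in the half-plane corresponding to $e_i$. It has an equation $\vartheta=\vartheta_i$, and $s=kt$ along it.

A {\em height function} is a map $\tau:\Theta\to\mb{S}^1=\mb{R}/\mb{Z}$ which is locally isometric on each edge and such that, at every vertex, the even edges leave upwards and the odd edges leave downwards. It defines a map
\[
M\to Y\times\mb{S}^1,\qquad (y,x)\mapsto(y,\tau(x)),
\]
which is a local isometry on $M^\circ$ and has local degree $k_v$ along $\Sigma_v$. If vertices of equal height have equal labels, this is a geodesic branched cover with branch set $\bigcup_vF_v\times\{\tau(v)\}$. It is simple if all the heights are distinct and all the $k_v$ are equal to $2$.

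\subsection{Enclosing patterns}
A {\em path of length} $L$ in $\Theta$ is a sequence $e^0,v_1,e^1,\dots,v_L,e^L$ of consecutive edges and vertices with $e^{j-1}\ne e^j$ for all $j$. We call the $v_j$ its {\em vertices}.

\begin{dfn}[Path Above a Point, Run]
Let $y\in Y$. A path {\em lies above} $y$ if, for every $j$, either $y\in F_{v_j}$ or the edges $e^{j-1},e^j$ are paired over $y$. In the first case $v_j$ is a {\em branch vertex}. A {\em run} is a maximal block of consecutive vertices that are not branch vertices.
\end{dfn}

\begin{dfn}[Enclosing]
\label{dfn:enclosing}
A set of walls {\em encloses} $y$ if none of them contains $y$, and a lift of $y$ to $\mb{H}^n$ lies in a bounded component of the complement of their preimages. The pattern $\Theta$ is {\em enclosing} if there is $L$ such that, for all $y\in Y$, every path of length $L$ above $y$ has a run whose labels enclose $y$.
\end{dfn}

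\subsection{Fully ramified covers contain tori}

\begin{proof}[Proof of Proposition \ref{pro:regular}]
The cover $M$ is locally ${\rm CAT}(0)$, so by \cite[Proposition II.4.14]{BH} it is enough to find a locally isometric map from a flat torus to $M$. This is clear if the branch set is empty. A complete totally geodesic submanifold of $\mb{H}^n\times\mb{R}$ of dimension $n-1\ge2$ has the form $\mb{H}^{n-2}\times\mb{R}$ or $\mb{H}^{n-1}\times\{t\}$. A component of the branch set of the first kind contains a flat torus, and a finite cover of this torus lifts to $M$.

Suppose that all components are of the second kind. Choose components $F\times\{t\}$ and $F'\times\{t'\}$ with $F\cap F'\ne\emptyset$ and with $t'-t>0$ minimal, where we allow $F'=F$ and $t'=t+1$. The intersection $F\cap F'$ is closed, totally geodesic and of dimension at least $n-2\ge1$, so it contains a closed geodesic $\gamma$. By minimality, the open annulus $\gamma\times(t,t')$ misses the branch set.

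Replace $\gamma$ by a multiple, so that all the lifts of this annulus to $M$ have degree one. As the cover is fully ramified, each end of a lifted annulus is also an end of a different lifted annulus. The angle between the two is a positive multiple of $2\pi$, measured either way around the singular locus. There are finitely many lifts, so we can form a cyclic chain of them in which consecutive annuli are different. This chain is the required torus.
\end{proof}

\section{From first order to negative curvature}
\label{sec:first order}

Fix a pattern $\Theta$ and keep the notation of Section \ref{sec:geometry}. We regard the curvature tensor as a quadratic form $R$ on $2$-vectors, with $R(X\wedge X')$ equal to the sectional curvature when $X,X'$ are orthonormal.

\subsection{Twisted products and cones}
Near $\Sigma_v$ all our metrics have the form
\begin{equation}
\label{eq:twisted}
g=g_\Omega+W^2g_F,
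\end{equation}
where $g_\Omega$ is a metric of curvature $K$ on $\Omega$ or on the punctured $\Omega$, and $W$ is a positive function on $\Omega\times F$. Put $f=\log W$. For fields $V,V'$ on $\Omega$ and $X,X'$ on $F$ we have $\nabla_VX=\nabla_XV=(Vf)X$, and the slices $\Omega\times\{x\}$ are totally geodesic. It follows that
\begin{gather*}
R(V,V')X=0,\qquad R(X,V)V'=-\frac{\nabla_\Omega^2W(V,V')}{W}X,\\
R(X,X')V=X(Vf)X'-X'(Vf)X .
\end{gather*}
The slices $\{\omega\}\times F$ are umbilic, so the Gauss equation gives the remaining components. Thus the curvature operator has the following blocks.
\begin{itemize}
\item The line $\Lambda^2T\Omega$ splits off, with eigenvalue $K$.
\item On $TF\otimes T\Omega$ the diagonal block is $-{\rm id}\otimes\nabla^2_\Omega W/W$.
\item On $\Lambda^2TF$ the diagonal block is the curvature operator of the slice metric $W^2g_F$ minus $|d_\Omega f|^2\,{\rm id}$.
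\item The off-diagonal block between the last two has norm at most a dimensional constant times $|d_Fd_\Omega f|$.
\end{itemize}

\begin{lemma}
\label{lem:twisted}
There is $c>0$, depending only on $F$, such that the metric \eqref{eq:twisted} has negative curvature operator at $(\omega,x)$ provided that, at this point,
\[
K<0,\qquad \|W(\omega,\cdot)-1\|_{C^2(F)}\le c,\qquad c\,\nabla^2_\Omega W>|d_Fd_\Omega\log W|^2g_\Omega .
\]
\end{lemma}

\begin{proof}
As $F$ is hyperbolic, for small $c$ the block on $\Lambda^2TF$ is at most $-1/2$. The last hypothesis then lets the two diagonal blocks absorb the off-diagonal one.
\end{proof}

For a positive function $p=p(s)$ define
\[
g_p=p^{-2}ds^2+s^2d\vartheta^2,\qquad \phi^p_i=A_p(s)-s\cos(\vartheta-\vartheta_i),\qquad A_p(s)=\int_0^s(1-p^{-2}).
\]
The constant function $p=k$ gives the cone metric $g_k$, and $p=1$ gives the Euclidean plane. Note that
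\begin{equation}
\label{eq:slope}
\phi_i^k=-t/k\quad\text{on the $i$-th leg.}
\end{equation}

\begin{lemma}
\label{lem:cones}
Let $p\ge1$ be smooth, bounded and non-decreasing on an interval $(0,s_1]$. For the metric $g_p$ the following holds.
\begin{enumerate}
\item The curvature is $K=-pp'/s$.
\item The function $\phi^p_i$ is convex, and its gradient is bounded in terms of $\sup p$.
\item If $\Psi=\Psi(s)$ satisfies $\Psi''\ge m$ and $\Psi'/s\ge m$ at a point, with $m\ge0$, then $\nabla^2\Psi\ge mg_p$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the orthonormal frame $p\partial_s,\ s^{-1}\partial_\vartheta$. Item (1) is the usual formula for a surface of revolution. The Hessian of a function $\Psi(s)$ is diagonal, with entries $p(p\Psi')'$ and $p^2\Psi'/s$, which gives (3). The Hessian of $\phi_i^p$ is also diagonal, with entries
\[
pp'\big(1+p^{-2}-\cos(\vartheta-\vartheta_i)\big)\qquad\text{and}\qquad\frac{p^2-1}{s}\big(1-\cos(\vartheta-\vartheta_i)\big).
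\]
Both are non-negative. The gradient bound is clear from the definition.
\end{proof}

We will also use the following comparison. If $p$ is close to $k$, then the Levi-Civita connections of $g_p$ and $g_k$ differ by a tensor of norm $O(|p'|+|p-k|/s)$. Hence
\begin{equation}
\label{eq:cosh}
\big|\nabla^2_{g_p}\cosh r-\nabla^2_{g_k}\cosh r\big|\le C|r|\big(|p'|+|p-k|/s\big),
\end{equation}
while $\nabla^2_{g_k}\cosh r=\cosh(r)\,dr^2\ge0$.

\subsection{Admissible deformations}
The curvature form of $g_0$ is non-positive, and its kernel consists of the $2$-vectors $X\wedge\partial_t$. For a smooth symmetric $2$-tensor $h$ on $M^\circ$ and a horizontal vector $X$, set
\[
Q(h)(X)=-\frac{d}{d\ep}\Big|_{\ep=0}R_{g_0+\ep h}(X\wedge\partial_t).
\]
This is linear in $h$ and quadratic in $X$. If $B$ is a symmetric tensor that vanishes on $\partial_t$ and $u$ is a function, the standard variation formula gives
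\begin{equation}
\label{eq:Q}
Q(B+u\,dt^2)=\tfrac12\partial_t^2B+\tfrac12\nabla_Y^2u .
\end{equation}

Near $\Sigma_v$, given functions $q=q(s)$ and $\Phi=\Phi(\omega,x)$, let
\[
h_{q,\Phi}=\frac{d}{d\ep}\Big|_{\ep=0}\Big(g_{k+\ep q}+(\cosh r+\ep\Phi)^2g_F\Big)=-2k^{-3}q\,ds^2+2\cosh(r)\Phi\,g_F .
\]
The description of the blocks, Lemma \ref{lem:cones}(1) and \eqref{eq:cosh} show that, for $X$ tangent to $F$,
\begin{equation}
\label{eq:Qlocal}
Q(h_{q,\Phi})(\alpha\partial_r+X)=\alpha^2\,\frac{kq'}{s}+|X|^2\,\frac{\partial_t^2\Phi+E_q}{\cosh r},\qquad |E_q|\le C|r|\Big(|q'|+\frac{|q|}{s}\Big).
\end{equation}

\begin{dfn}[Admissible Tensor]
A smooth symmetric $2$-tensor $h$ on $M^\circ$ is {\em admissible} if, on some neighborhood of each $\Sigma_v$, it equals $h_{q,\Phi}$ with
\[
q=bs^{3/2}-a,\qquad \Phi=bs^{3/2}+\lambda_0+\sum_{i=1}^{2k}\lambda_i\phi_i^k .
\]
Here $a,b\ge0$ are constants and $\lambda_0,\dots,\lambda_{2k}\ge0$ are smooth functions on $F_v$, all depending on $v$.
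\end{dfn}

Admissible tensors form a convex cone, which contains all compactly supported tensors. From now on we regard $Q(h)$ as a continuous function on the bundle $\mc{E}\to M^\circ$ of unit horizontal vectors. By \eqref{eq:Qlocal} and Lemma \ref{lem:cones}, for admissible $h$ the function $Q(h)$ is bounded below. If moreover $b>0$ at every vertex, then $Q(h)\to+\infty$ uniformly at $\Sigma$. We fix one admissible tensor $h_*$ with $b>0$ at every vertex.

\begin{pro}
\label{pro:realize}
If some admissible tensor $h$ satisfies $\inf Q(h)>0$, then $M$ admits a smooth Riemannian metric with negative curvature operator.
\end{pro}

\begin{proof}
Adding a small multiple of $h_*$, we can assume that $b>0$ at every vertex. Near $\Sigma_v$ define
\[
p_\ep=k+\ep(bs^{3/2}-a),\qquad W_\ep=\cosh r+\ep\Big(bs^{3/2}+\lambda_0+\sum_i\lambda_i\phi_i^{p_\ep}\Big).
\]
The family $g_{p_\ep}+W_\ep^2g_F$ starts at $g_0$ with derivative $h$. Interpolate between it and $g_0+\ep h$ with a fixed cutoff function. We obtain a smooth family of metrics $g_\ep$ on $M^\circ$ with derivative $h$, which equals $g_{p_\ep}+W_\ep^2g_F$ on a fixed neighborhood of each $\Sigma_v$. Below, $C$ denotes constants that do not depend on $\ep$.

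{\slshape Step (1): near $\Sigma$.} For small $\ep$ we have $p_\ep>1$ and $p_\ep'>0$, so $K<0$. By Lemma \ref{lem:cones} and \eqref{eq:cosh},
\[
\nabla^2_\Omega W_\ep\ge\ep\big(\tfrac34bs^{-1/2}-C\big)g_{p_\ep}.
\]
Moreover $|d_Fd_\Omega\log W_\ep|\le C\ep$ and $\|W_\ep(\omega,\cdot)-1\|_{C^2(F)}\le C(s^2+\ep)$. So there is $s_0>0$ such that, for all small $\ep>0$, Lemma \ref{lem:twisted} applies on $\{0<s\le s_0\}$.

{\slshape Step (2): away from $\Sigma$.} The complement of the sets $\{s<s_0\}$ is a compact subset of $M^\circ$. There we have $R_{g_\ep}=R_{g_0}+\ep\dot R+O(\ep^2)$. The form $R_{g_0}$ is non-positive, and $\dot R=-Q(h)$ is negative definite on its kernel. By compactness, $R_{g_0}+\ep_1\dot R$ is negative definite for some $\ep_1>0$. For $0<\ep\le\ep_1$ we have
\[
R_{g_0}+\ep\dot R\le\frac{\ep}{\ep_1}\big(R_{g_0}+\ep_1\dot R\big),
\]
so $R_{g_\ep}$ is negative definite for small $\ep>0$. Fix such an $\ep$ for which Step (1) also holds.

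{\slshape Step (3): smoothing.} Let $0<\rho<s_0$. We make three changes on $\{s\le\rho\}$.
\begin{itemize}
\item Replace $\cosh r$ by $1+\chi(s/\rho)(\cosh r-1)$, where $\chi$ is smooth, equal to $0$ on $[0,1/2]$ and equal to $1$ near $[1,\infty)$. Since $\cosh r-1=O(s^2)$, the Hessian of the new function is bounded independently of $\rho$.
\item Replace $p_\ep$ by a smooth function $p$ which equals $1$ on an interval $[0,\rho_1]$, has $p'>0$ on $(\rho_1,\rho]$, and equals $p_\ep$ on $[\rho/2,\rho]$. Replace $\phi_i^{p_\ep}$ by $\phi_i^p$ plus the constant that makes the two agree for $s\ge\rho/2$.
\item In $W_\ep$, replace $s^{3/2}$ by a function $\Psi$ which equals $s^{3/2}$ on $[\rho/2,\rho]$ and whose derivative is concave and is a multiple of $s$ near $0$. Then $\Psi''$ and $\Psi'/s$ are at least $\frac34\rho^{-1/2}$ on $(0,\rho]$.
\end{itemize}
The metric $g_p$ and the resulting function $W$ are smooth across the tip. By Lemma \ref{lem:cones}, on $\{s\le\rho\}$ we have
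\[
\nabla^2_\Omega W\ge\big(\tfrac34\ep b\rho^{-1/2}-C\big)g_p,
\]
with $C$ independent of $\rho$. The bound $|d_Fd_\Omega\log W|\le C\ep$ persists, and $W(\omega,\cdot)$ has changed by $O(\rho)$ in $C^2(F)$. So, for $\rho$ small, the hypotheses of Lemma \ref{lem:twisted} hold with room to spare, except that $K=0$ on the disc $\{s\le\rho_1\}$.

To correct this, keep $W$ and add to $p$ a small positive multiple of $s^2\chi_1(s)$, where $\chi_1$ equals $1$ near $[0,\rho_1]$ and is supported in $[0,\rho)$. The metric stays smooth, now $K<0$ everywhere, and the other hypotheses are open conditions. Doing this at every vertex finishes the proof.
\end{proof}

\section{The obstruction vanishes}
\label{sec:dual}

In this section we prove Theorem \ref{thm:criterion}. In view of Proposition \ref{pro:realize}, we assume that no admissible tensor satisfies $\inf Q(h)>0$, and we show that $\Theta$ is not enclosing.

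\subsection{The dual measure}

\begin{lemma}
\label{lem:measure}
There is a Borel probability measure $\mu$ on $\mc{E}$ such that $\int Q(h)\,d\mu\le0$ for every admissible $h$.
\end{lemma}

\begin{proof}
Let $h_1=h_*,h_2,\dots,h_l$ be admissible and let $0<\eta\le1$. The convex hull of the image of $(Q(h_1),\dots,Q(h_l)):\mc{E}\to\mb{R}^l$ meets $(-\infty,\eta)^l$. Indeed, otherwise a separating hyperplane would give a convex combination $h$ of the $h_j$ with $Q(h)\ge\eta$. So there is a finitely supported probability measure for which all the $Q(h_j)$ have integral less than $\eta$.

These measures form a net, indexed by $\eta$ and by the finite set $\{h_j\}$. The net is tight, because $Q(h_*)$ is proper and bounded below. Let $\mu$ be a weak cluster point. Each $Q(h)$ is continuous and bounded below, so its integral is lower semicontinuous, and the conclusion follows.
\end{proof}

If $h$ has compact support in $M^\circ$, then both $h$ and $-h$ are admissible and $\int Q(h)\,d\mu=0$.

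By a {\em tensor measure} we mean a finite Borel measure $S$ with values in the positive semidefinite symmetric $2$-vectors. We write $|S|$ for its trace and $\langle B,S\rangle$ for the integral of a symmetric tensor $B$ against it. Near a wall, $S^{rr}$ is the positive measure obtained by contracting $S$ with $dr^2$.

\begin{dfn}[Stationary, Crossing]
A tensor measure $S$ on $Y$ is {\em stationary} if $\langle\nabla^2u,S\rangle=0$ for every smooth function $u$. It {\em does not cross} the wall $F$ if $S^{rr}(\{|r|\le\delta\})=o(\delta^2)$ as $\delta\to0$.
\end{dfn}

Let $T$ be the push-forward to $M^\circ$ of $X\otimes X\,d\mu(X)$. The manifold $M^\circ$ is covered by two kinds of product regions: the sets $Y\times{\rm int}(e)$, and the sets ${\rm int}(F_v^\pm)\times{\rm int}(e\cup e')$, where $e,e'$ are paired over that side of $F_v$. Testing with the tensors $B$ in \eqref{eq:Q} gives $\partial_t^2T=0$ in the sense of distributions. Therefore, on each product region,
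\[
T=T_t\,dt,\qquad\text{with $T_t$ a tensor measure that is an affine function of $t$.}
\]
We write $T_{e,t}$ for this family on $Y\times e$, and $T_e$ for its value at the midpoint of $e$. Testing with $u\,dt^2$ in \eqref{eq:Q} shows that every $T_{e,t}$ is stationary. Since $\mu\ne0$, some $T_e$ is non-zero.

The values of a non-negative affine function on an interval are comparable on compact subintervals of the interior. This gives a constant $c>0$ with the following properties. Let $v$ be an endpoint of $e$, and let $t$ be the distance from $v$, ranging over the half of $e$ that contains $v$.
\begin{enumerate}
\item[(T1)] On $Y$ we have $ct\,T_e\le T_{e,t}\le2T_e$. The upper bound holds on all of $e$.
\item[(T2)] On $Y-F_v$ we have $T_{e,t}\ge cT_e$.
\item[(T3)] If $e$ and $e'$ are paired over a side of $F_v$, then $cT_e\le T_{e'}\le c^{-1}T_e$ on the interior of that side.
\end{enumerate}

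\subsection{The measure does not cross the labels}
The next lemma is where the excess of cone angle is spent.

\begin{lemma}
\label{lem:no cross}
If $v$ is an endpoint of $e$, then $T_e$ does not cross $F_v$.
\end{lemma}

\begin{proof}
Fix a smooth non-decreasing function $q_1$ that equals $-1$ near $0$, vanishes on $[3k,\infty)$, and has positive derivative on $[k,2k]$. For small $\delta$ put $q(s)=q_1(s/\delta)$. The tensor $h_{q,0}$, extended by zero, is admissible.

Consider the terms of \eqref{eq:Qlocal}. The coefficient $kq'/s$ is non-negative, and it is at least a constant times $\delta^{-2}$ on the box $|r|\le\delta$, $\delta\le t\le3\delta/2$. Since $|r|\le s$, the error $E_q$ is bounded independently of $\delta$. It vanishes unless $0<|r|\le3\delta$ and $t\le3\delta$. So Lemma \ref{lem:measure} and (T1) give
\[
\delta^{-2}\int_\delta^{3\delta/2}T_{e,t}^{rr}(\{|r|\le\delta\})\,dt\le C\delta\sum_{e'\ni v}|T_{e'}|(\{0<|r|\le3\delta\})=o(\delta).
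\]
By (T2), this implies $T_e^{rr}(\{0<|r|\le\delta\})=o(\delta^2)$. By (T1), it implies $T_e^{rr}(F_v)=o(\delta)$, and so $T_e^{rr}(F_v)=0$.
\end{proof}

\begin{lemma}
\label{lem:split}
Let $S$ be stationary and suppose that it does not cross the wall $F$. Then the restriction of $S$ to the interior of either side of $F$ is stationary.
\end{lemma}

\begin{proof}
Consider the side $r>0$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Let $\chi_\delta=\chi(r/\delta)$ on the collar, extended by $0$ and $1$. For a smooth function $u$ we have
\[
0=\langle\chi_\delta\nabla^2u,S\rangle+2\langle d\chi_\delta\cdot du,S\rangle+\langle u\nabla^2\chi_\delta,S\rangle ,
\]
where
\[
\nabla^2\chi_\delta=\delta^{-2}\chi''dr^2+\delta^{-1}\chi'\tanh(r)\,(g_Y-dr^2).
\]
Put $m_\delta=\delta^{-2}S^{rr}(\{|r|\le\delta\})$ and $m_\delta'=|S|(\{0<r\le\delta\})$. Both tend to $0$. The third term above is $O(m_\delta+m'_\delta)$. By Cauchy-Schwarz, the second is $O((m_\delta m_\delta')^{1/2})$. The first converges to the integral of $\nabla^2u$ against the restriction of $S$, which therefore vanishes.
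\end{proof}

\subsection{The measure vanishes along enclosing runs}

\begin{lemma}
\label{lem:vanish}
Let $e^0,v_1,\dots,v_l,e^l$ be a path above $y$ whose labels enclose $y$. Then $T_{e^l}$ vanishes on a neighborhood of $y$.
\end{lemma}

\begin{proof}
Let $O_j$ be the interior of the side of $F_{v_j}$ that contains $y$. Put $C_0=Y$ and $C_j=O_1\cap\dots\cap O_j$. We claim that the restriction of $T_{e^j,t}$ to $C_j$ is stationary for all $t$.

This holds for $j=0$. Assume it for $j-1$. The restriction of $T_{e^{j-1},t}$ to $C_{j-1}$ is at most $2T_{e^{j-1}}$, so it does not cross $F_{v_j}$ by Lemma \ref{lem:no cross}. By Lemma \ref{lem:split}, its restriction to $C_j$ is stationary. Over $C_j\subset O_j$, the family $T_{e^j,t}$ is the affine continuation of the family $T_{e^{j-1},t}$. Stationarity is a linear condition, so the claim follows.

Let $S$ be the lift to $\mb{H}^n$ of the restriction of $T_{e^l}$ to $C_l$. Then $\langle\nabla^2u,S\rangle=0$ for all compactly supported $u$. Let $\tilde y$ be a lift of $y$, and let $P$ be the component of the preimage of $C_l$ containing it. By assumption $P$ is bounded. The preimage of $C_l$ is locally an intersection of finitely many open half-spaces, so it meets some neighborhood $U$ of $\bar P$ only in $P$. Choose $u$ compactly supported in $U$ and equal to $\cosh d(\tilde y,\cdot)$ near $\bar P$. On $P$ we have $\nabla^2u=u\,g_{\mb{H}^n}$. Hence $\int_Pu\,d|S|=0$, and $S$ vanishes on $P$.
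\end{proof}

\subsection{The measure spreads along paths}

\begin{lemma}
\label{lem:spread}
Let $y$ be in the support of $T_e$, and let $v$ be an endpoint of $e$. There is an edge $e'\ne e$ at $v$ such that the path $e,v,e'$ lies above $y$, and $y$ is in the support of $T_{e'}$.
\end{lemma}

\begin{proof}
If $y\notin F_v$, this follows from (T3). Let $y\in F_v$ and suppose, for a contradiction, that all the other edges $e'$ at $v$ have $T_{e'}=0$ on a neighborhood $U$ of $y$. By (T3), $T_e$ vanishes on $U-F_v$. By Lemma \ref{lem:no cross}, on $U\cap F_v$ it involves only vectors tangent to $F_v$.

Let $e$ be the $i$-th edge at $v$. Choose a smooth function $\lambda\ge0$ on $F_v$, supported in $U\cap F_v$, with $\lambda(y)>0$. Choose a smooth function $\zeta$ on the punctured cone such that:
\begin{itemize}
\item it is supported so close to the tip that the support of $\lambda\zeta$ projects into $U$;
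\item near the tip it equals $\zeta_0+\phi_i^k$, for some constant $\zeta_0>0$;
\item its restriction to the $i$-th leg is convex.
\end{itemize}
This is possible for small $\zeta_0$, because by \eqref{eq:slope} the restriction starts as $\zeta_0-t/k$. The restriction is not affine, so its second derivative $\zeta''$ is positive somewhere.

The tensor $h_{0,\lambda\zeta}$ is admissible, and on its support $T$ is carried by $F_v\times e$. So \eqref{eq:Qlocal} and Lemma \ref{lem:measure} give
\[
\int\zeta''(t)\Big(\int_{F_v}\lambda\,d|T_{e,t}|\Big)dt\le0 .
\]
By (T1), $\lambda T_e$ vanishes on $F_v$. Thus $T_e$ vanishes near $y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Under the assumption made at the start of this section, choose an edge $e^0$ and a point $y$ in the support of $T_{e^0}$. By Lemma \ref{lem:spread}, there are arbitrarily long paths above $y$ such that $y$ is in the support of $T_e$ for each of their edges $e$. By Lemma \ref{lem:vanish}, no run of such a path has labels enclosing $y$. So $\Theta$ is not enclosing.

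Consequently, for an enclosing pattern some admissible tensor satisfies $\inf Q(h)>0$, and Proposition \ref{pro:realize} applies.
\end{proof}

\section{Enclosing patterns exist}
\label{sec:existence}

Let $Y_0=\Gamma\backslash\mb{H}^n$ be as in Theorem \ref{thm:main}. We first find a finite cover in which each point is surrounded by many more walls than pass through it. We then use these walls as random labels.

\subsection{Many walls}
Let $\mc{H}$ be the space of hyperplanes of $\mb{H}^n$ and let $\nu$ be an invariant Radon measure on it. We use the following consequence of Ratner's theorems, written in terms of hyperplanes rather than frames.

\begin{thm}[{\cite{MoSh}, see also \cite[Section 3]{BFMS}}]
\label{thm:equi}
Let $n\ge3$. Let $\mc{H}_1,\mc{H}_2,\ldots\subset\mc{H}$ be the sets of lifts of a sequence of distinct closed connected immersed totally geodesic hypersurfaces of $Y_0$. There are $c_i>0$ such that
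\[
\frac1{c_i}\sum_{H\in\mc{H}_i}f(H)\longrightarrow\int f\,d\nu
\]
for every continuous compactly supported function $f$ on $\mc{H}$.
\end{thm}

The convergence is uniform over the translates of $f$ by a compact set of isometries. As $\Gamma$ is cocompact and preserves each $\mc{H}_i$, it is uniform over all translates of $f$.

\begin{lemma}
\label{lem:walls}
There are an orientable finite cover $Y\to Y_0$, a finite set $\mc{F}$ of walls of $Y$, and integers $N>3(n+1)D$ such that the following holds for all $y\in Y$.
\begin{enumerate}
\item At most $D$ members of $\mc{F}$ contain $y$.
\item There are subsets $A_0(y),\dots,A_n(y)\subset\mc{F}$, each with at least $N$ elements, such that any choice of one wall from each of them encloses $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a compact simplex in $\mb{H}^n$ with an interior point $o$. Choose small relatively compact neighborhoods $\mc{U}_0,\dots,\mc{U}_n\subset\mc{H}$ of the hyperplanes of its facets, such that any choice of one hyperplane from each $\mc{U}_j$ bounds a compact simplex with $o$ in its interior. Let $R$ be such that all these hyperplanes meet the ball $B(o,R)$.

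The sets $\mc{U}_j$ have positive measure, while the hyperplanes through $o$ form a compact set of measure zero. By Theorem \ref{thm:equi}, for some large $i$ there are integers $N>3(n+1)D$ such that every translate of every $\mc{U}_j$ contains at least $N$ members of $\mc{H}_i$, and every point lies on at most $D$ members of $\mc{H}_i$.

Let $H\in\mc{H}_i$. Its stabilizer $\Gamma_H$ acts cocompactly on $H$, so only finitely many double cosets $\Gamma_H\gamma\Gamma_H$ satisfy $d(H,\gamma H)\le2R$. The subgroup $\Gamma_H$ is separable in $\Gamma$ by \cite{Long,Ber}. Hence it is contained in a finite-index subgroup that avoids all the non-trivial ones among these double cosets. Let $\Gamma_1$ be the normal core of that subgroup. Then two distinct members of $\mc{H}_i$ in the same $\Gamma_1$-orbit are at distance more than $2R$. In particular, each orbit projects to an embedded hypersurface of $Y_1=\Gamma_1\backslash\mb{H}^n$.

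Let $Y\to Y_1$ be the cover defined by $\Gamma_1\to H_1(Y_1;\mb{Z}/2\mb{Z})$. Every class in $H^1(Y_1;\mb{Z}/2\mb{Z})$ pulls back to zero, so $Y$ is orientable and the preimage of each of our hypersurfaces is a wall. Let $\mc{F}$ be the set of these walls. Property (1) is clear.

For (2), lift $y$ to a point $go$, with $g$ an isometry. Let $A_j(y)$ be the set of walls having a lift in $g\,\mc{U}_j$. Each wall has at most one lift that meets $B(go,R)$. Therefore $A_j(y)$ has at least $N$ elements and none of them contains $y$. The enclosing property follows from the choice of the $\mc{U}_j$.
\end{proof}

\subsection{Random labels}
We use the Local Lemma of Erd\H{o}s and Lov\'asz \cite{EL} in the following form, which is \cite[Lemma 5.1.1]{AS} with weights equal to twice the probabilities. Consider finitely many events, each determined by a subset of a family of independent random variables. Suppose that, for each event, the probabilities of all the events sharing a variable with it, itself included, add up to at most $1/4$. Then with positive probability none of the events occurs.

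\begin{pro}
\label{pro:labels}
Let $Y$ and $\mc{F}$ be as in Lemma \ref{lem:walls}. There is $L$ with the following property. Let $\Theta$ be a finite connected $4$-valent graph of girth greater than $L$, with the edges numbered at each vertex. Then the vertices can be labeled by members of $\mc{F}$ so that, for all $y\in Y$, every path of length $L$ above $y$ has a run whose labels enclose $y$.
\end{pro}

\begin{proof}
Let $m=|\mc{F}|$ and choose the labels independently and uniformly in $\mc{F}$. The {\em profile} of a point $y$ records the sets $A_0(y),\dots,A_n(y)$ and, for each wall of $\mc{F}$, which of its sides contain $y$. The number $\Pi$ of profiles is finite and independent of $L$ and $\Theta$.

Call a path {\em bad for} $y$ if it lies above $y$ and each of its runs {\em misses} some $A_j(y)$, meaning that no label of the run belongs to that set. This event depends only on the profile of $y$ and on the labels of the vertices of the path. If a path above $y$ is not bad, then one of its runs encloses $y$, by Lemma \ref{lem:walls}(2). So we want no path of length $L$ to be bad for any profile.

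Fix $y$, a directed edge $e^0$, an index $j$, and $l\le L$. Consider the expected number of bad paths of length $l$ starting with $e^0$ in which the vertices before the first branch vertex have labels outside $A_j(y)$. Let $S_l$ be its maximum over $e^0$ and $j$, so that $S_0=1$. By the girth assumption, the vertices of such a path are distinct, and their labels are independent.

We condition on the label of the first vertex. If the label does not contain $y$, then it has to lie outside $A_j(y)$, which has probability at most $1-N/m$, and it determines the next edge. The label contains $y$ with probability at most $D/m$. In this case there are $3$ choices for the next edge, and $n+1$ choices for the set missed by the next run. Hence
\[
S_l\le\kappa S_{l-1},\qquad\text{where}\qquad\kappa=1-\frac Nm+\frac{3(n+1)D}{m}<1 .
\]
So the expected number of bad paths of length $l$ starting with $e^0$ is at most $(n+1)\kappa^l$.

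Now fix a vertex $v$. A bad path of length $L$ having $v$ as a vertex splits at $v$ into two bad paths starting with edges at $v$. They have disjoint sets of vertices, and their lengths add up to $L-1$. There are $L$ possible positions for $v$ and $12$ choices for the two edges. So, summing over all profiles, the events that involve the label of $v$ have total probability at most
\[
12\,\Pi\,L\,(n+1)^2\kappa^{L-1}.
\]
Each event involves $L$ labels. The Local Lemma therefore applies as soon as $12\,\Pi L^2(n+1)^2\kappa^{L-1}\le1/4$, which holds for large $L$.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

\subsection{Simple covers and Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $Y$ and $\mc{F}$ from Lemma \ref{lem:walls}, and $L\ge2$ from Proposition \ref{pro:labels}. As free groups are residually finite, the wedge of two circles has a finite connected cover $\Theta$ of girth greater than $L$. Map each of the two circles homeomorphically onto $\mb{S}^1$. The induced map $\tau:\Theta\to\mb{S}^1$ has two upward and two downward edges at each vertex. Number them so that the upward ones are even. Perturb $\tau$ so that the vertices have distinct heights, and give the edges the lengths pulled back by $\tau$.

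Label $\Theta$ as in Proposition \ref{pro:labels}. The result is an enclosing pattern with a height function. By Section \ref{sec:geometry}, $M=M(\Theta)$ is a simple geodesic branched cover of $Y\times\mb{S}^1$. By Theorem \ref{thm:criterion}, it admits a metric with negative curvature operator.
\end{proof}

\subsection{Higher branching and Theorem \ref{thm:new}}

\begin{proof}[Proof of Theorem \ref{thm:new}]
Keep the pattern $\Theta$ of the previous proof and fix a vertex $v$, with edges $e_1,\dots,e_4$. Let $\Theta_k$ be the union of $k$ copies of $\Theta$, indexed by $j\in\mb{Z}/k\mb{Z}$, with the copies of $v$ identified. At the common vertex, give the $j$-th copy of $e_i$ the number $4j+i$. This pattern inherits a height function, so $M_k=M(\Theta_k)$ is a geodesic branched cover of $Y\times\mb{S}^1$. Permuting the copies cyclically defines an orientation-preserving action of $\mb{Z}/k\mb{Z}$ on $M_k$. It fixes $\Sigma_v$ and its quotient is $M$.

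Two visits of a path in $\Theta_k$ to the common vertex are separated by at least $L$ other vertices, because of the girth of $\Theta$. So every path of length $2L+1$ contains a subpath of length $L$ that does not have $v$ among its vertices. This subpath lies in one copy of $\Theta$. Hence $\Theta_k$ is enclosing, and $M_k$ admits a metric with negative curvature operator by Theorem \ref{thm:criterion}.

The projection $M_k\to\Theta_k$ has a section, obtained by choosing a point in each component $\Sigma_w$ of the singular locus and joining these points inside the products $Y\times e$. So $b_1(M_k)\ge b_1(\Theta_k)\ge k$, and the $M_k$ fall into infinitely many homotopy types. It remains to show that, for large $k$, the manifold $M_k$ is not homotopy equivalent to a locally symmetric manifold $Z$. Such a $Z$ would have rank one and be negatively curved, since it is aspherical of dimension at least $4$ and $\pi_1(M_k)$ is Gromov hyperbolic.

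As $b_1(Z)>0$, property (T) excludes the quaternionic and octonionic cases. The projection $M_k\to Y$ is a retraction onto a copy of $Y$. By Sampson's theorem \cite{Sam}, a harmonic map from a compact K\"ahler manifold to $Y$ has rank at most $2$. Since $n\ge3$, this excludes the complex case.

For the real case we use a finiteness argument of the type introduced in \cite{GT}. Let $G_k$ be the group of all lifts of the $\mb{Z}/k\mb{Z}$-action to the universal cover of $M_k$. It contains $\pi_1(M_k)$ as a normal subgroup of index $k$, and it contains a rotation of order $k$ around a lift of $\Sigma_v$. A finite group acting effectively on a closed aspherical manifold with centerless fundamental group injects into the outer automorphism group, by a theorem of Borel \cite{CR}. So $G_k$ embeds in ${\rm Aut}(\pi_1(M_k))$.

If $Z$ is real hyperbolic, Mostow rigidity then realizes $G_k$ as a cocompact lattice in ${\rm Isom}^+(\mb{H}^{n+1})$ of covolume ${\rm vol}(Z)/k$. Lifting a fixed triangulation of $(M,\Sigma_v)$ shows that the simplicial volume of $M_k$ is $O(k)$, so these covolumes are bounded. As $n+1\ge4$, there are only finitely many conjugacy classes of lattices of bounded covolume, by Wang's theorem \cite{Wang}. Each of them has torsion of bounded order. Hence $k$ is bounded, which finishes the proof.
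\end{proof}

\end{document}
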